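\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\newcommand{\ls}[1]{(\!(#1)\!)}

\begin{document}

\title{Cyclic covers lift in towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a cyclic cover of curves in characteristic $p$, we show that every lift of an intermediate cover extends, after a finite extension of the base, to a lift of the whole cover. This proves Sa\"idi's refinement of the Oort conjecture and shows that every $\Z_p$-tower of curves lifts to characteristic zero.
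\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $R$ be a complete discrete valuation ring with residue field $k$. Let $Z$ be a smooth projective connected curve over $k$ with a faithful action of a finite group $G$. A \emph{lift} of $(Z,G)$ to $R$ is a smooth projective $R$-curve with an action of $G$, together with an equivariant identification of its special fibre with $Z$. The Oort conjecture, proved by Obus--Wewers \cite{OW} and Pop \cite{Pop}, says that if all stabilizers are cyclic, then a lift exists for some $R$ of characteristic zero. A lift of $(Z,G)$ induces a lift of $(Z/H,G/H)$ for every normal subgroup $H$. Sa\"idi \cite{Saidi} conjectured that for cyclic $G$ every lift of the quotient arises in this way after enlarging $R$. This statement is known as the refined Oort conjecture. We prove it in the following form.

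\begin{thm}\label{main}
Assume that the stabilizers of $G$ on $Z$ are cyclic. Let $H$ be a normal subgroup of $G$, and let $\cY$ be any lift of $(Z/H,G/H)$ to $R$. Then there are a finite extension of discrete valuation rings $R\subseteq R'$ and a lift $\cZ$ of $(Z,G)$ to $R'$ such that $\cZ/H$ and $\cY_{R'}$ are isomorphic as lifts.
\end{thm}

The Oort conjecture lifts each layer of an infinite tower separately. Theorem~\ref{main} makes these lifts compatible, and so gives the Oort conjecture for the group $\Z_p$.

\begin{cor}\label{towers}
Let $\overline W$ be the integral closure of $W(k)$ in an algebraic closure of its fraction field. Every $\Z_p$-tower $\cdots\to Z_2\to Z_1\to Z_0$ of smooth projective connected curves over $k$ is the special fibre of a $\Z_p$-tower of smooth projective curves over $\overline W$.
\end{cor}

Lifts of cyclic covers of degree $p$ and $p^2$ were constructed by Sekiguchi--Oort--Suwa \cite{SOS} and Green--Matignon \cite{GM}. Obus and Wewers build lifts one layer at a time, but under restrictions on the ramification and on the lift of the previous layer. Pop removes the first restriction by deforming the whole cover in characteristic $p$, which gives no control over the lift of a subcover. For the refined conjecture, Dang proved the equal characteristic analogue \cite{Dang1} and treated covers of degree four in mixed characteristic \cite{Dang2}. These are the closest earlier results known to us.

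We show that the deformation space of a cyclic cover of degree $p^n$ is flat over that of its subcover of degree $p^{n-1}$ (Theorem~\ref{flat}). To do so we compare the number of equations with the dimension of the special fibre, as is done for Galois deformation rings \cite{Bockle,KW}. The deformation theory is modelled on that of Bertin--M\'ezard \cite{BM}, and the parameter count in characteristic $p$ is a relative version of those of Pries--Zhu \cite{PZ} and Dang--Hippold \cite{DH}. The usual obstruction space is too large for this argument, and our main task is to cut it down. One ingredient is that $\tau(z)-z$ divides $\tau^p(z)-z$ for every automorphism $\tau$ of a disc, a fact used by Lubin in his proof of Sen's theorem \cite{Lubin}. No previously known case of the Oort conjecture is used.

\textbf{Notation.} A \emph{coefficient ring} is a complete noetherian local ring $A$ with residue field $k$, and $\m_A$ is its maximal ideal. Maps between power series rings over $A$ are local $A$-algebra homomorphisms, and derivations are continuous. For $k$-vector spaces $V'\subseteq V$ we write $[V:V']=\dim_k V/V'$.

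\section{Review of cyclic covers}

Let $G=\langle\sigma\rangle$ be a cyclic group of order $p^n$ acting faithfully on $k\ps z$, with ring of invariants $k\ps t$. Let $v$ be the $z$-adic valuation. We use the ramification theory of \cite[Chapters IV and VI]{Serre}. The lower breaks $\ell_1<\dots<\ell_n$ are given by $\ell_j+1=v(\sigma^{p^{j-1}}z-z)$. For nonzero $x\in k\ls z$ we have
\begin{equation}\label{raise}
v\bigl((\sigma^{p^{j-1}}-1)x\bigr)\geq v(x)+\ell_j,\quad\text{with equality if }p\nmid v(x).
\end{equation}
The upper breaks $u_1<\dots<u_n$ are determined by
\begin{equation}\label{breaks}
\ell_1=u_1,\qquad \ell_j-\ell_{j-1}=p^{j-1}(u_j-u_{j-1})\quad(j\geq2).
\end{equation}
The subextension of degree $p^{n-1}$ over $k\ls t$ has upper breaks $u_1,\dots,u_{n-1}$, and hence lower breaks $\ell_1,\dots,\ell_{n-1}$.

By Artin--Schreier--Witt theory, $\Z/p^n$-torsors over a field $E$ of characteristic $p$ are classified by $W_n(E)/(\mathrm{Frob}-1)$, and passing to a quotient group corresponds to truncation. For $E=k\ls t$, every class has a representative $(f_1,\dots,f_n)$ in which each $f_i$ is a linear combination of monomials $t^{-j}$ with $j>0$ and $p\nmid j$. Let $m_i$ be the pole order of $f_i$, with $m_i=0$ if $f_i=0$. If the vector is nonzero, then the largest upper break is
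\begin{equation}\label{schmid}
\max_i\ p^{n-i}m_i;
\end{equation}
see \cite{Garuti}. In particular $p\nmid u_1$ and $u_j\geq pu_{j-1}$. By \eqref{breaks}, no $\ell_j$ is divisible by $p$. Moreover $\ell_j\leq p^{j-1}u_j$, so for $n\geq2$ we have
\begin{equation}\label{gap}
\ell_n>\ell_n-\ell_{n-1}\geq p^{n-1}u_{n-1}\geq p\ell_{n-1}.
\end{equation}

We next formulate the local lifting problem. Here $G=\langle\sigma\rangle$ may be any finite cyclic group acting faithfully on $k\ps z$. Let $H$ be a subgroup, and write $k\ps z^H=k\ps y$. Let $\Lambda$ be a coefficient ring, and suppose we are given an automorphism $s$ of $\Lambda\ps y$ that lifts $\sigma|_{k\ps y}$ and satisfies $s^{|G/H|}=1$.

Let $A$ be a coefficient ring over $\Lambda$. A \emph{pair} over $A$ consists of an automorphism $\sigma_A$ of $A\ps z$ lifting $\sigma$ and a map $\phi\colon A\ps y\to A\ps z$ lifting the inclusion. We call the pair a \emph{solution} if
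\[
\sigma_A\phi=\phi s.
\]
We are free to change the parameters $y$ and $z$ in these definitions. The following lemma shows that a solution is the same as a lift of the action of $G$ with the prescribed quotient.

\begin{lem}\label{rigid}
Let $(\sigma_A,\phi)$ be a solution. Then $A\ps z$ is free of rank $|H|$ over $A\ps y$, and its only $A\ps y$-automorphism that is trivial modulo $\m_A$ is the identity. Moreover $\sigma_A^{|G|}=1$, and $\phi$ identifies $A\ps y$ with $A\ps z^H$.
\end{lem}

\begin{proof}
By passing to the limit we may assume that $A$ is artinian. The elements $1,z,\dots,z^{|H|-1}$ form a basis, because they do so modulo $\m_A$ and $A\ps z$ is flat over $A$. The algebra $A\ls z$ is \'etale over $A\ls y$ since its reduction is, so its automorphisms are determined by their reductions. Applying this to $\sigma_A^{|G|}$ gives $\sigma_A^{|G|}=1$. Finally, $A\ls z$ is an $H$-torsor over $A\ls y$ since its reduction is. Thus $A\ps z^H=A\ls y\cap A\ps z=A\ps y$.
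\end{proof}

We pass between local and global covers by the usual patching principle (compare \cite{BM,GM}).

\begin{lem}\label{patch}
Let $Z\to Y$ be a finite map of smooth curves over $k$ that is \'etale outside a finite set $B\subset Y$. Let $\cY$ be a smooth lift of $Y$ to an artinian coefficient ring. Then completion along $B$ is an equivalence from finite flat lifts of $Z$ over $\cY$ to families of finite flat lifts of the completions of $Z$ over the rings $\widehat{\cO}_{\cY,b}$, $b\in B$.
\end{lem}

\begin{proof}
Finite \'etale covers lift uniquely over $\cY\setminus B$ and over the punctured formal discs at $B$. The assertion therefore follows from formal gluing of vector bundles \cite{BL}.
\end{proof}

\section{The strategy}\label{strategy}

Suppose that $|G|=p^n$ and $|H|=p$, and fix $\Lambda$ and $s$ as above. Put $u_0=-1$ and
\[
e=u_n-u_{n-1}.
\]
For an artinian coefficient ring $A$ over $\Lambda$, let $F(A)$ be the set of solutions over $A$ modulo the relation $(\sigma_A,\phi)\sim(g\sigma_Ag^{-1},g\phi)$. Here $g$ runs through the automorphisms of $A\ps z$ that are trivial modulo $\m_A$.

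\begin{prop}\label{strategy prop}
The functor $F$ is pro-represented by a coefficient ring $\cR$ over $\Lambda$ with the following two properties:
\begin{enumerate}
\item\label{P1} $\cR\cong\Lambda\ps{x_1,\dots,x_h}/(r_1,\dots,r_{h-e})$ for some $h\geq e$;
\item\label{P2} $\dim\cR/\m_\Lambda\cR\leq e$.
\end{enumerate}
\end{prop}

The proof occupies Section~\ref{proof}. We first deduce the theorems from it.

\begin{thm}\label{flat}
The ring $\cR$ is flat over $\Lambda$, and $\cR/\m_\Lambda\cR$ is a complete intersection of dimension $e$. There is a solution over a coefficient ring that is finite and flat over $\Lambda$.
\end{thm}

\begin{proof}
By property (\ref{P2}), we can choose $r_{h-e+1},\dots,r_h\in\Lambda\ps{x_1,\dots,x_h}$ so that $r_1,\dots,r_h$ reduce to a system of parameters of $k\ps{x_1,\dots,x_h}$. This system is a regular sequence, which gives the assertion about $\cR/\m_\Lambda\cR$. By the local criterion for flatness \cite[Corollary to Theorem 22.5]{Matsumura}, both $\cR$ and $\Lambda'=\cR/(r_{h-e+1},\dots,r_h)$ are flat over $\Lambda$. The ring $\Lambda'$ is finite over $\Lambda$ because $\Lambda'/\m_\Lambda\Lambda'$ is finite over $k$.

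The map $\cR\to\Lambda'$ gives compatible elements of $F(\Lambda'/\m_{\Lambda'}^j)$ for all $j$. Automorphisms of the disc lift along surjections of coefficient rings, so these elements have compatible representatives. Their limit is a solution over $\Lambda'$.
\end{proof}

\begin{thm}\label{local}
Let $G$ be any finite cyclic group acting faithfully on $k\ps z$, let $H$ be any subgroup, and let $s$ be as above with $\Lambda=R$. Then there is a solution over a discrete valuation ring that is a finite extension of $R$.
\end{thm}

\begin{proof}
We replace $R$ by finite extensions whenever necessary. By induction on $|H|$, we may assume that $|H|$ is prime.

\emph{Case 1: $G$ is a $p$-group.} Take $\Lambda'$ as in Theorem~\ref{flat}, divide by a minimal prime, and normalize.

For the other cases, note that any lift $g$ of a nontrivial automorphism of $k\ps y$ has a fixed point in $\m_R$ after enlarging $R$. This follows from Weierstrass preparation applied to $g(y)-y$.

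\emph{Case 2: $|H|=d$ is prime to $p$.} Choose $y$ so that $s(y)=yw$ for a unit $w$, and adjoin $z=y^{1/d}$. This lifts the extension $k\ps z/k\ps y$. Put $\sigma_R(z)=zw^{1/d}$, taking the root that lifts $\sigma(z)/z$. This defines a solution.

\emph{Case 3: $|H|=p$.} Write $G=P\times C$, where $P$ is a $p$-group and $d=|C|$ is prime to $p$. By Case 1 we may assume that $d>1$. Choose $y$ to be an eigenvector for $C$. Then $s$ preserves the ideal $(y)$, since it defines the fixed locus of $C$. We have $R\ps y^C=R\ps{y_1}$ with $y_1=y^d$. Write $k\ps z^C=k\ps{z_1}$. Case 1 gives a solution $(\sigma_1,\phi_1)$ for the action of $G/C\cong P$ on $k\ps{z_1}$ and the automorphism $s$ of $R\ps{y_1}$.

We may arrange that the geometric fibre of this cover over $y_1=0$ is a single point. Indeed, $H$ acts transitively on the fibre, so the stabilizer $P'\subseteq P$ of one of its points satisfies $P'H=P$. If $P\neq H$, this forces $P'=P$, because $P$ is a cyclic $p$-group. If $P=H$, then $s$ is trivial on $R\ps{y_1}$, and we subtract from $\phi_1(y_1)$ its value at a fixed point of $\sigma_1$.

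Move this single point to $z_1=0$. Then $\sigma_1(z_1)=z_1w$ and $\phi_1(y_1)=z_1^pw'$ for units $w$ and $w'$. Adjoin $z=z_1^{1/d}$, and put
\[
\sigma_R(z)=zw^{1/d},\qquad \phi(y)=z^p(w')^{1/d},
\]
taking the roots that have the required reductions. The elements $\sigma_R\phi(y)$ and $\phi s(y)$ are unit multiples of $z^p$ with the same $d$-th power and the same reduction. They are therefore equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose one point $a$ in each $G$-orbit of ramification points of $Z\to Z/H$, and let $b$ be its image. The stabilizer of $b$ in $G/H$ is $G_a/H_a$. Apply Theorem~\ref{local} to the action of $G_a$ on $\widehat{\cO}_{Z,a}$ and the action of $G_a/H_a$ on $\widehat{\cO}_{\cY,b}$, using a common extension $R'$ for all $a$. Inducing from $G_a$ to $G$ gives an equivariant lift of the completion of $Z\to Z/H$ along its branch locus.

By Lemma~\ref{patch}, we obtain compatible equivariant finite flat covers of $\cY_{R'}$ modulo each power of $\m_{R'}$. By Grothendieck's existence theorem, they come from an equivariant finite flat cover $\cZ\to\cY_{R'}$. The curve $\cZ$ is projective and flat over $R'$ with special fibre $Z$, so it is smooth. The map $\cZ/H\to\cY_{R'}$ is finite and birational with normal target, so it is an isomorphism.
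\end{proof}

\begin{proof}[Proof of Corollary~\ref{towers}]
Lift the curve $Z_0$ to $W(k)$, and apply Theorem~\ref{main} to each layer in turn. The resulting increasing sequence of finite extensions of $W(k)$ embeds in $\overline W$.
\end{proof}

\begin{rem}
\begin{enumerate}[a)]
\item[]
\item Taking $H=G$ in Theorem~\ref{local} gives another proof of the theorem of Obus--Wewers and Pop. Taking $R$ of characteristic $p$ recovers the theorem of \cite{Dang1}.
\item The argument does not identify the extension $R'$. In particular, it does not decide whether every action of $\Z/p^n$ lifts to $W(k)[\zeta_{p^n}]$.
\end{enumerate}
\end{rem}

\section{The proof of Proposition \ref{strategy prop}}\label{proof}

Put $q=p^{n-1}$, $\tau=\sigma^q$ and $\ell=\ell_n$, so that $H=\langle\tau\rangle$. Choose the parameter of $\Lambda\ps y$ so that its reduction is $y=\prod_{i=0}^{p-1}\tau^i(z)$. We use the operators
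\[
Q=1+\sigma+\dots+\sigma^{q-1},\qquad N_H=1+\tau+\dots+\tau^{p-1},\qquad N=N_HQ.
\]
Note that $(\sigma-1)Q=\tau-1$. The group $G$ acts by conjugation on the derivations of $k\ls z$, and it preserves the lattices
\[
\Theta=k\ps z\frac{d}{dz}\ \subset\ M=k\ps z\frac{d}{dy}.
\]
By restriction, $M$ is the module of derivations from $k\ps y$ to $k\ps z$. We have $M^H=k\ps y\,d/dy$, and $M^G$ is free of rank one over $k\ps t$. Finally, put
\[
\delta=\tau(z)-z,\qquad c=\frac{dz/z}{dy/y}\in k\ls z.
\]
The different of $k\ls z/k\ls y$ has valuation $v(dy/dz)=(p-1)(\ell+1)$. Together with the choice of $y$, this gives
\begin{equation}\label{c}
\delta\Theta=z^{p(\ell+1)}M,\qquad v(c)=-(p-1)\ell,\qquad N_H(c)=1.
\end{equation}

Let $A'\to A$ be a surjection of artinian coefficient rings over $\Lambda$ whose kernel $(\eps)$ has length one. Let $(\sigma',\phi')$ be a pair over $A'$ that reduces to a solution over $A$. We define its \emph{error} $\mu\in M$ by
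\begin{equation}\label{error}
\sigma'\phi's^{-1}=\phi'+\eps\mu.
\end{equation}
Every solution over $A$ lifts to a pair over $A'$. The other pairs with the same reduction are $((1+\eps\eta)\sigma',\phi'+\eps\alpha)$ for $\eta\in\Theta$ and $\alpha\in M$, and their errors are
\begin{equation}\label{change}
\mu+\eta+(\sigma-1)\alpha.
\end{equation}
Thus a solution over $A$ lifts to a solution over $A'$ exactly when $\mu$ vanishes in the space of coinvariants $(M/\Theta)_G$. Taking $A'=k[\eps]$ shows that the tangent space of $F$ is $(M/\Theta)^G$. These two spaces are the cokernel and kernel of $\sigma-1$ on the finite dimensional space $M/\Theta$, so they have the same dimension $h$.

Solutions are compatible with fibre products of artinian rings. The automorphisms defining the equivalence relation lift along surjections, and they act freely by Lemma~\ref{rigid}. Schlessinger's criterion \cite[Theorem 2.11]{Schlessinger} therefore shows that $F$ is pro-represented by a coefficient ring $\cR$. To prove property (\ref{P1}), we find $e$ independent linear conditions satisfied by all errors.

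\begin{lem}\label{constraint}
Every error lies in $V=V_0+(\sigma-1)M$, where
\[
V_0=\{\mu\in M : Q\mu=c\theta\text{ for some }\theta\in(\delta\Theta)^G\}.
\]
\end{lem}

\begin{proof}
Put $\tau'=(\sigma')^q$. The element $y'=\prod_{i=0}^{p-1}(\tau')^i(z)$ becomes $H$-invariant over $A$. By Lemma~\ref{rigid}, we can write $y'=\phi'(w)+\eps a$ with $a\in k\ps z$ and with $w\in A'\ps y$ congruent to $y$ modulo $\m_{A'}$. Replace $\phi'$ by $\phi'+\eps a\,d/dy$, which changes the error by an element of $(\sigma-1)M$. We then have $\phi'(w)=y'$, and we show that the new error $\mu$ lies in $V_0$.

By Lemma~\ref{rigid} we have $(\tau')^p=1+\eps\theta$ for some $\theta\in\Theta$. The derivation $\theta$ is $G$-invariant, because $\sigma'$ commutes with $(\tau')^p$. Let $\delta'=\tau'(z)-z$. Since $\delta'$ divides $\tau'(f)-f$ for every $f\in A'\ps z$, we can write
\[
\eps\,\theta(z)=(\tau')^p(z)-z=\delta'g,\qquad g\in A'\ps z.
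\]
The image of $\delta'$ in $A\ps z$ is not a zero divisor, since it is a unit in $A\ls z$. Hence $g$ is a multiple of $\eps$, and so $\theta\in(\delta\Theta)^G$.

Iterating \eqref{error} and using $s^q=1$ gives $\tau'\phi'=\phi'+\eps Q\mu$. Evaluating at $w$, we find
\[
\eps\,(Q\mu)(y)=\tau'(y')-y'
=\bigl((\tau')^p(z)-z\bigr)\prod_{i=1}^{p-1}(\tau')^i(z)
=\eps\,\theta(z)\,\frac yz.
\]
Since $\theta(z)y/z=c\,\theta(y)$, this says that $Q\mu=c\theta$.
\end{proof}

The size of $V_0$ is controlled by the following computation.

\begin{lem}\label{gamma}
Assume that $n\geq2$. We can write $c=Qb+\gamma$, where $b\in k\ls z$ satisfies $v(b)>-p\ell$ and $\gamma\in k\ls t$ has a pole of order exactly $e$ in $t$.
\end{lem}

\begin{proof}
We first note that if $f\in k\ls z$ is nonzero and $N_Hf=0$, then $f=(\tau-1)x$ for some $x$ with $v(x)=v(f)-\ell$. Indeed, the equation is solvable by additive Hilbert 90, and every solution has $v(x)\leq v(f)-\ell$ by \eqref{raise}. Choose $x$ with maximal valuation. Then $p\nmid v(x)$, since otherwise we could cancel the leading term of $x$ by an element of $k\ls y$. So equality holds in \eqref{raise}.

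Put $\rho=\sigma^{q/p}$ and $m=\ell_{n-1}$. By \eqref{c}, both $(\sigma-1)c$ and $(\rho-1)c$ are killed by $N_H$, and $p\nmid v(c)$. Using \eqref{raise} and the previous paragraph, we find $b$ and $b_1$ with
\begin{align*}
(\tau-1)b&=(\sigma-1)c, & v(b)&=-p\ell+\ell_1,\\
(\tau-1)b_1&=(\rho-1)c, & v(b_1)&=-p\ell+m.
\end{align*}
The element $\gamma=c-Qb$ is killed by $\sigma-1$, so it lies in $k\ls t$. Similarly,
\[
b_2=(1+\sigma+\dots+\sigma^{q/p-1})b-b_1
\]
is killed by $\tau-1$, so it lies in $k\ls y$. It satisfies $v(b_2)>-p\ell$. In characteristic $p$ we have $Q=(\rho-1)^{p-1}(1+\sigma+\dots+\sigma^{q/p-1})$, and therefore
\[
\gamma=c-(\rho-1)^{p-1}b_1-(\rho-1)^{p-1}b_2.
\]

We compare the three terms. None of the integers $-p\ell+jm$ with $1\leq j\leq p-1$ is divisible by $p$. Thus \eqref{raise} gives
\[
v\bigl((\rho-1)^{p-1}b_1\bigr)=-p\ell+pm.
\]
The lower break of $\rho$ on $k\ls y$ is also $m$, so on this subfield $\rho-1$ raises $v$ by at least $pm$. Hence $v((\rho-1)^{p-1}b_2)>-p\ell+pm$. Finally, $v(c)=-p\ell+\ell>-p\ell+pm$ by \eqref{gap}. It follows that $v(\gamma)=-p(\ell-m)$, which equals $-p^ne$ by \eqref{breaks}.
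\end{proof}

\begin{prop}\label{codim}
We have $[M:V]\geq e$.
\end{prop}

\begin{proof}
Let $J=NV=NV_0$. If $\mu\in V_0$ and $Q\mu=c\theta$ with $\theta\in(\delta\Theta)^G$, then $N\mu=\theta$ by \eqref{c}. We claim that
\begin{equation}\label{J}
J\subseteq t^e\,Q(M^H).
\end{equation}
If $n=1$, then $Q=1$ and $e=\ell+1$, so the right side is $(\delta\Theta)^G$ by \eqref{c}, and the claim follows. Suppose that $n\geq2$. Take $\mu$ and $\theta$ as above, and take $b$ and $\gamma$ as in Lemma~\ref{gamma}. By \eqref{c}, the derivation $\kappa=\mu-b\theta$ lies in $M$. Since $\theta$ is invariant, we have $Q\kappa=\gamma\theta$. This is again invariant, so $(\tau-1)\kappa=(\sigma-1)Q\kappa=0$. Thus $\gamma\theta\in Q(M^H)$, which proves \eqref{J}.

Let $M_0$ be the kernel of $N$ on $M$. Then
\[
[M:V]=[NM:J]+[M_0:V\cap M_0],\qquad V\cap M_0=(V_0\cap M_0)+(\sigma-1)M.
\]
An element of $V_0\cap M_0$ is killed by $Q$, and hence by $\tau-1$. So $V_0\cap M_0$ is the kernel of $Q$ on $M^H$, and its image in the Tate cohomology group $\widehat H^{-1}(G,M)=M_0/(\sigma-1)M$ is a quotient of $\widehat H^{-1}(G/H,M^H)$.

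By the normal basis theorem, $M$ contains a free $k\ps t[G]$-module of finite codimension, and $M^H$ contains a free $k\ps t[G/H]$-module of finite codimension. Herbrand's lemma \cite[Chapter VIII, \S4]{Serre}, with dimensions in place of orders, shows that $\widehat H^{-1}$ and $\widehat H^0$ have the same finite dimension for each of these two modules. Therefore
\[
[M_0:V\cap M_0]\geq[M^G:NM]-[M^G:Q(M^H)].
\]
Adding $[NM:J]$ and using \eqref{J}, we obtain
\[
[M:V]\geq[M^G:J]-[M^G:Q(M^H)]\geq e.\qedhere
\]
\end{proof}

\begin{cor}
Property \textup{(\ref{P1})} holds.
\end{cor}

\begin{proof}
By \eqref{change}, every element of $\Theta+(\sigma-1)M$ is the error of a pair over $k[\eps]$, and so lies in $V$. By Proposition~\ref{codim}, the image $\overline V$ of $V$ in $(M/\Theta)_G$ therefore has dimension at most $h-e$. By Lemma~\ref{constraint}, it contains all obstructions. It remains to apply the standard bound for the number of relations, which we recall.

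Write $\cR=S/I$, where $S=\Lambda\ps{x_1,\dots,x_h}$ has maximal ideal $\n$ and $I\subseteq\n^2+\m_\Lambda S$. By the Artin--Rees lemma, for large $j$ the surjection
\[
S/(\n I+\n^j)\longrightarrow \cR/\m_\cR^j
\]
has kernel $I/\n I$. Lift the universal solution over $\cR/\m_\cR^j$ to a pair over the source. Formula \eqref{error} then defines an element of $M\otimes_k I/\n I$, and hence a linear map $o\colon(I/\n I)^\vee\to(M/\Theta)_G$.

For $\lambda\neq0$, let $S_\lambda$ be the quotient of the source by $\ker\lambda$. Then $o(\lambda)$ is the obstruction to lifting the universal solution to $S_\lambda$, so it lies in $\overline V$. If it were zero, the projection $\cR\to\cR/\m_\cR^j$ would lift to a map $\cR\to S_\lambda$. This map would be surjective, since $I\subseteq\n^2+\m_\Lambda S$, and it would kill $\m_\cR^j$. That is impossible, because $S_\lambda$ has greater length than $\cR/\m_\cR^j$. Thus $o$ is injective, and $I$ can be generated by $h-e$ elements.
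\end{proof}

To prove property (\ref{P2}), we pass to projective curves. Choose a Witt vector $(f_1,\dots,f_n)$ for $k\ls z/k\ls t$ as in \eqref{schmid}. The same vector defines a $G$-cover $Z\to\PP^1_k$ that is branched only at $t=0$, where it completes to the given extension. Put $Y=Z/H$.

For a $k$-scheme $T$, let $\cH(T)$ be the groupoid of finite locally free maps $Z'\to Y\times T$ of degree $p$, together with an action of $G$ on $Z'$ lifting the action on $Y$. We require that $Z'\to T$ be smooth, that its geometric fibres be connected of genus $g(Z)$, and that $G$ act faithfully on each of them.

\begin{prop}\label{parameters}
Let $\Omega\supseteq k$ be an algebraically closed field. Every object $Z'$ of $\cH(\Omega)$ is defined over an algebraically closed subfield of transcendence degree at most $e$ over $k$.
\end{prop}

\begin{proof}
The $G$-cover $Z'\to\PP^1_\Omega$ has quotient $Y_\Omega$, so it is given by a Witt vector $(f_1,\dots,f_{n-1},f)$ with $f\in\Omega(t)$. We may change $f$ by any $g^p-g$ with $g\in\Omega(t)$. By partial fractions, we can thus assume that $f$ is a linear combination of the functions $t_x^{-j}$ with $x\in\PP^1(\Omega)$, $j>0$ and $p\nmid j$. Here $t_x=t-x$ for $x\neq\infty$, and $t_\infty=1/t$.

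Let $w_x$ be the largest upper break of $Z'\to\PP^1_\Omega$ at a branch point $x$. Each faithful character of $G$ has conductor exponent $w_x+1$ at $x$. The Riemann--Hurwitz and conductor--discriminant formulas give
\[
2g(Z')-2g(Y)=(p^n-p^{n-1})\Bigl(-2+\sum_x(w_x+1)\Bigr).
\]
Comparing with the same formula for $Z$, we find that $\sum_x(w_x+1)=u_n+1$.

By \eqref{schmid}, the function $f$ has poles only at branch points, and its pole order at $x$ is at most $w_x$. So the position of $x$ and the polar part of $f$ there involve at most $w_x+1$ elements of $\Omega$. If $n=1$, the total is at most $u_1+1=e$.

If $n\geq2$, then $0$ is a branch point, and $w_0\geq pu_{n-1}$. The position of this point is defined over $k$, and the polar part there has at most
\[
w_0-\lfloor w_0/p\rfloor\leq(w_0+1)-(u_{n-1}+1)
\]
coefficients. The total is thus at most $(u_n+1)-(u_{n-1}+1)=e$. In both cases $Z'$, with its action and its map to $Y$, is defined over the algebraic closure of the field generated by these elements over $k$.
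\end{proof}

\begin{cor}
Property \textup{(\ref{P2})} holds.
\end{cor}

\begin{proof}
The stack of rank $p$ vector bundles on $Y$ is algebraic and locally of finite type \cite[Th\'eor\`eme 4.6.2.1]{LMB}. An algebra structure with a compatible action of $G$ is given by finitely many maps of vector bundles subject to closed conditions, and the remaining requirements on $Z'$ are open. So $\cH$ is an algebraic stack locally of finite type over $k$. Its objects are generically \'etale covers, and hence have no infinitesimal automorphisms. Thus $\cH$ is a Deligne--Mumford stack \cite[Th\'eor\`eme 8.1]{LMB}.

Choose an \'etale map $U\to\cH$, with $U$ an affine scheme of finite type over $k$, and a point $u\in U(k)$ mapping to $Z$. By Lemmas~\ref{rigid} and~\ref{patch}, the deformation functor of $Z$ in $\cH$ is the restriction of $F$ to artinian $k$-algebras. Therefore
\[
\widehat{\cO}_{U,u}\cong\cR/\m_\Lambda\cR.
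\]

Let $\xi$ be a generic point of $U$, and let $\Omega$ be an algebraic closure of $k(\xi)$. By Proposition~\ref{parameters}, the corresponding object of $\cH(\Omega)$ is defined over an algebraically closed subfield $\Omega_0$ of transcendence degree at most $e$. The fibre of $U\to\cH$ over this $\Omega_0$-point is \'etale over $\Omega_0$, so each of its $\Omega$-points is defined over $\Omega_0$. It follows that $k(\xi)\subseteq\Omega_0$. Hence $\dim\cR/\m_\Lambda\cR\leq\dim U\leq e$.
\end{proof}

\end{document}
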